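# Concordance classes of 1|1-dimensional Euclidean field theories are K-theory

Claude

*Autonomous unpublished manuscript*

**Abstract.** Stolz and Teichner conjectured that 1|1-dimensional Euclidean field theories over a manifold, up to concordance, form its K-theory. Stoffel extended the conjecture to the twisted K-theory of orbifolds. We prove both statements, and the version for a compact gauge group, for theories whose state spaces are Fréchet modules depending on a finite jet of the collar. The result holds in every degree, over $\mathbb R$ and $\mathbb C$. We assume no finite rank, local triviality, self-adjointness or spectral condition.

## 1. Introduction

A 1|1-dimensional Euclidean field theory (EFT) over a manifold $X$ assigns topological vector spaces to superpoints in $X$ and operators to superpaths. A graded vector bundle $Z$ with connection gives a theory $E_Z$ by super parallel transport [D]. Stolz and Teichner conjectured that $Z\mapsto E_Z$ identifies $K^0(X)$ with the concordance classes of EFTs over $X$ [ST11, §1.5]. This is the one-dimensional model for their conjecture on topological modular forms.

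Stoffel recovered the equivariant Chern character from the theories $E_Z$ [St1]. He then formulated the conjecture for twisted orbifolds, noting that it was open even for untwisted manifolds [St2, §1.1].

The best previous results known to me are these.

* Spaces of theories *over a point*, modelled by self-adjoint operators, represent K-theory [ST04, HST, C]. Ulrickson [U] proved a degree-zero version for families whose state modules embed in finite-rank bundles. In these results the worldline does not move in the parameter space.
* Berwick-Evans [BE2] constructed a surjection to $KO^n(X)$ from reflection-positive theories defined on nearly constant superpaths, assuming that smooth energy cutoffs exist. He left the classification up to concordance open. For finite gauge groups he had earlier classified low-energy effective theories up to stable isomorphism [BE1].
* Grady and Pavlov [GP] proved in general that concordance classes of extended field theories have a classifying space.

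Fix $\mathbb F=\mathbb C$ or $\mathbb R$, and write $K$ for complex or real K-theory accordingly. Let $\mathfrak X$ be one of the following, not necessarily compact:

* **(O)** an orbifold with a twist $\tau$, given by a graded gerbe with connection;
* **(G)** a manifold with an action of a compact Lie group, which is gauged. Here $\tau=0$.

A theory has *order $k$* if its state spaces depend on the collar of a superpoint only through its $k$-jet. The operators may depend on the whole superpath.

**Theorem A.** *For all $n\in\mathbb Z$ and $k\ge0$, concordance classes of $\tau$-twisted theories of degree $n$ and order $k$ form a group under direct sum. There is a natural isomorphism*
$$\operatorname{ind}\colon\ 1|1\text{-}\mathrm{EFT}^{\tau+n}_k[\mathfrak X]\ \xrightarrow{\ \cong\ }\ K^{\tau+n}(\mathfrak X),\qquad \operatorname{ind}E_Z=[Z].$$

In particular, every degree-zero theory of finite order over a manifold is concordant to parallel transport in a finite-rank bundle, and $Z\mapsto E_Z$ induces a ring isomorphism from $K^0(X)$. Gauged theories give $K_G^n(X)$.

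**Scope.** Definitions in this subject vary, and §2 states ours in full. Our worldlines are those of [St1]. As in [ST11], intervals may have length zero and state modules need not be locally free. Degrees and twists are implemented by Clifford actions and twisted descent data.

We make two restrictions relative to [ST11]: state modules are Fréchet, and the order is finite. Order $1$ is the collar-independent case, in which the state space depends only on the superpoint, as in [BE2]. If dependence on the entire germ of the collar is allowed, our index is still defined, because it uses only constant paths. The map from K-theory to concordance classes is then split injective, and its image contains every theory of finite order. I do not prove that it is surjective in that setting.

**Method.** An infinite-rank theory need not come from a superconnection, and evolution equations in Fréchet modules need not be solvable. We therefore deform theories using only the operators they already provide. Section 3 proves three facts:

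1. The supercharge can be changed by any smoothing operator.
2. A pair of states can be removed by giving it infinite mass.
3. Every massive theory is null-concordant.

The third is an Eilenberg swindle along the renormalization flow. Sections 4–7 deduce Theorem A.

## 2. Field theories

### 2.1 Modules

Parameter spaces $S$ are real supermanifolds, possibly with corners. We write $\mathcal O(S)$ for the smooth $\mathbb F$-valued functions. A *module over $S$* is a $\mathbb Z/2$-graded Fréchet $\mathcal O(S)$-module. Tensor products are completed and projective, with $\otimes$ taken over $\mathcal O(S)$ and $\hat\otimes$ over $\mathbb F$. Pullback is extension of scalars. Estimates on derivatives include odd derivatives and are taken on compact subsets of the reduced manifold.

We use two standard facts.

**(F1)** Modules and their maps glue along open covers, by partitions of unity (cf. [NS, Appendix A]). The pullback of $\mathcal V$ along $Y\times S\to S$ is the space $\mathcal O(Y)\hat\otimes\mathcal V$ of smooth $\mathcal V$-valued functions. Restriction to a closed submanifold is a quotient map.

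**(F2)** A homogeneous $R\in\mathcal V\otimes\mathcal W$ is a sum $\sum v_i\otimes w_i$ of homogeneous terms, with $(v_i)$ bounded and $(w_i)$ absolutely summable [T, Theorem 45.1]. We write
$$R=\alpha\beta,\qquad \alpha=(v_i)\colon\ell^1\to\mathcal V,\qquad \beta=(w_i)\in\ell^1\hat\otimes\mathcal W,$$
and grade $\ell^1$ so that $\beta$ is even. Under a continuous $\mathcal O(S)$-valued pairing, a summable column and a bounded row give a matrix with $\sum_i\sup_j\|w_iv_j\|_{C^N}<\infty$ for every $N$. This matrix is a smooth function on $S$ with values in the compact operators on $\ell^1$.

### 2.2 Theories over a manifold

Give $\mathbb R^{1|1}$ the product and left-invariant vector field
$$(t,\theta)(t',\theta')=(t+t'+\theta'\theta,\ \theta+\theta'),\qquad D=\partial_\theta+\theta\partial_t.$$
Our $t$ is the negative of the one in [St1]. A Euclidean structure on a family of 1|1-manifolds is an odd vertical vector field $D$, given up to sign, such that $D,D^2$ span the vertical tangent bundle. Once the sign is chosen, there are charts in $S\times\mathbb R^{1|1}$ differing by left translations [St1, Appendix B].

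A *superinterval* over $X$ is, locally in $S$, a map $\gamma\colon S\times\mathbb R^{1|1}\to X$ together with $S$-points $a\le b$ of $\mathbb R^{1|1}$. Inequalities refer to reduced times, and only the germ of $\gamma$ along $[a,b]$ matters.

Let $J=J^kX$ be the supermanifold of $k$-jets, with coordinates $\gamma,D\gamma,\dots,D^k\gamma$. Thus $J^0X=X$ and $J^1X=\Pi TX$. The constant jets form a closed submanifold $X\subset J$. For a module $V$ over $J$, let $V_a$ be its pullback along the jet $j_a\gamma\colon S\to J$.

**Definition 2.1.** A *theory of order $k$ over $X$* consists of:

* modules $V,W$ over $J$ and an even pairing $W\otimes V\to\mathcal O(J)$, written $wv$;
* for each superinterval, even continuous module maps $V_a\to V_b$ and $W_b\to W_a$, written $U(b,a)v$ and $wU(b,a)$;
* when $a<b$, an even element $R(b,a)\in V_b\otimes W_a$.

These data are natural under base change and isomorphisms of superintervals, and satisfy
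$$
\begin{gathered}
U(a,a)=1,\qquad U(c,b)U(b,a)=U(c,a),\qquad (wU)v=w(Uv),\\
U(d,c)R(c,b)U(b,a)=R(d,a),\qquad Rv=Uv,\qquad wR=wU.
\end{gathered}\tag{1}
$$

This is a symmetric monoidal functor on the bordism category, written out on connected bordisms. The two kinds of superpoint give $V$ and $W$. Intervals give $U$, the left elbow of length zero gives the pairing, and right elbows give $R$.

Conversely, locally in $S$ every bordism is a disjoint union of intervals, elbows and circles. Assign $w\otimes v\mapsto wUv$ to a left elbow. To a circle assign the supertrace of $R$ on the circle cut open at a point. This is independent of the cut, since $R(c,a)=R(c,b)R(b,a)$ and the supertrace is cyclic. The relations (1) say that these assignments respect gluing. The sign of $D$ carries no further data: the flip axiom of [ST11] makes it act through the grading, and compatibility with that action is the evenness of the data.

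Theories have pullbacks, direct sums and tensor products.

**Lemma 2.2.** *Theories glue along open covers of $X$.*

*Proof.* Modules and pairings glue by (F1). Locally in $S$, subdivide a superinterval into pieces that each lie in one member of the cover. Near a parameter where its length is zero, one piece suffices. Define $U$ as the product over the pieces. Define $R$ by using $R$ on one piece and $U$ on the others. By (1), the choice of that piece is immaterial and refinement changes nothing. Near a given parameter, any two subdivisions can be compared with a third whose interior points avoid those of both. ∎

### 2.3 Degrees, twists and gauge fields

Let $Cl_n$ have $|n|$ anticommuting odd generators of square $-\operatorname{sign}(n)$. A theory has *degree $n$* if $Cl_n$ acts on the left of $V$ and the right of $W$, with $(wc)v=w(cv)$, $cU=Uc$ and $cR=Rc$.

In case (O), present $\mathfrak X$ by a proper étale groupoid $s,t\colon X_1\rightrightarrows X$. Present $\tau$ by a graded line bundle $L\to X_1$ with metric and connection, and an associative multiplication preserving both. A twisted theory is a theory $E$ over $X$ with an isomorphism $E_L\otimes s^*E\cong t^*E$ satisfying the cocycle condition.

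In case (G), a worldline carries a principal $G$-bundle, an equivariant map from it to $X$, and a connection along $D$. On a superinterval the bundle has a parallel trivialization, unique up to $G(S)$. A gauged theory is therefore a theory over $X$ with a smooth $G$-action: $V,W$ are equivariant modules, and all data are invariant under $S$-points of $G$. A full connection has one further free component, its curvature evaluated on $(D,D)$. Using full connections replaces $X$ by $X\times\mathfrak g$, which has the same equivariant K-theory.

From now on, subsets, functions, metrics and operators on $\mathfrak X$ are understood to be invariant, and operators supercommute with $Cl_n$. Invariant partitions of unity exist, and linear data can be made invariant by averaging. A *bundle* is a finite-rank, graded, $\tau$-twisted equivariant bundle of $Cl_n$-modules. A smooth bundle $Z$ has an invariant connection, and so gives a theory $E_Z$ with $V=Z$ and $W=Z^*$.

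A *concordance* $E_0\sim E_1$ is a theory over $\mathfrak X\times\mathbb R$ isomorphic to the pullback of $E_0$ over $(-\infty,0)$ and of $E_1$ over $(1,\infty)$. By Lemma 2.2 this is an equivalence relation.

### 2.4 The supercharge

On constant paths, define the odd endomorphism $Q$ of $V|_X$ by
$$U((0,\theta),0)=1+\theta Q.$$
Put $U(t)=U((t,0),0)$ and $T=U(1)$. Since $(t,0)$ is central, $U(t)$ commutes with $Q$. Applying (1) to $(0,\theta)(0,\theta')$ gives $\partial_tU(t)=-Q^2U(t)$.

Let $V_x$ be the pullback of $V$ to a point $x\in X$. We complexify when discussing eigenvalues. Then
$$Q_xv=\mu v\quad\Longrightarrow\quad T_xv=e^{-\mu^2}v.\tag{2}$$
Call $E$ *massive at $x$* if every eigenvalue of $Q_x$ lies in
$$\Omega=\{\mu:\operatorname{Re}\mu^2>0\}.$$
The set $\Omega$ is the union of two convex sectors.

By (F2), $T=\alpha\beta$, and $T_x$ has the same nonzero eigenvalues as the compact operator $(\beta\alpha)_x$. The corresponding eigenspaces are finite-dimensional and $Q_x$-invariant. Hence by (2),
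$$E\text{ is massive at }x\iff(\beta\alpha)_x\text{ has spectral radius}<1.\tag{3}$$

An endomorphism of $V|_X$ is *smoothing* if it is induced by an element of $(V\otimes W)|_X$. Smoothing operators form a left ideal.

## 3. Three deformations

### 3.1 Perturbing the supercharge

**Proposition 3.1.** *Let $B$ be an odd smoothing operator for $E$. There is a theory $E+B$, concordant to $E$, with the same state modules and supercharge $Q+B$.*

*Proof.* Represent $B$ by an odd tensor, extend it over $J$ by (F1), and average to make it invariant. Call the result $B\in V\otimes W$, and factor it as $\alpha\beta$. We sum the Dyson series.

For a module-valued function $f=f_0(t)+\theta f_1(t)$, put
$$\int_a^bf=\theta_bf_0(t_b)-\theta_af_0(t_a)+(t_b-t_a)\int_0^1f_1\big(t_a+r(t_b-t_a)\big)\,dr.\tag{4}$$
This equals $g(b)-g(a)$ whenever $Dg=f$, so it is additive in the interval and translation invariant. It uses only values of $f$ between $a$ and $b$.

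Set $R_0=U$, and for $p\ge1$ and $a\le b$ define
$$R_p(b,a)=\int_a^bU(b,x)B(x)R_{p-1}(x,a)\ \in V_b\otimes W_a.$$
The integrand is the product of the bounded row $U(b,x)\alpha(x)$, smooth on $x\le b$, and the summable column $h_p(x)=\beta(x)R_{p-1}(x,a)$, smooth on $x\ge a$. Seeley's continuous linear extension operator extends both to all $x$, so (4) applies. Splitting the integral at $b$ and using induction gives
$$R_p(c,a)=\sum_{i+j=p}R_i(c,b)R_j(b,a).\tag{5}$$

For convergence, translate so that $a=0$. Then $h_{p+1}=\mathcal Th_p$, where
$$(\mathcal Th)(x)=\int_0^x\kappa(x,y)h(y),\qquad \kappa(x,y)=\beta(x)U(x,y)\alpha(y).$$
By (F2), $\kappa$ is smooth with values in the Banach algebra $\mathcal L(\ell^1)$. Formula (4) splits $\mathcal T$ as $\mathcal T_0+\mathcal T_1$. Here
$$(\mathcal T_0h)(t,\theta)=\theta\,\kappa\big((t,\theta),(t,0)\big)h(t,0),$$
and $\mathcal T_1$ is an ordinary Volterra operator on the two components of $h$.

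Since $\mathcal T_0^2=0$, the operator $\mathcal T^2$ is an ordinary Volterra operator with a smooth Banach-algebra-valued kernel. Its iterated kernels decay factorially in every $C^N$ norm on compact sets. Hence $\sum h_p$ and $\Delta=\sum_{p\ge1}R_p$ converge absolutely.

Define $E+B$ by $U+\Delta$ and $R+\Delta$. Relations (1) follow from (5). The construction depends only on the tensor $B$ and commutes with tensoring by $E_L$, so it respects all the symmetries. On a constant path from $0$ to $(0,\theta)$, formula (4) gives $R_1=\theta B$ and $R_p=0$ for $p\ge2$. The supercharge is therefore $Q+B$.

For the concordance, perturb the pullback of $E$ to $\mathfrak X\times\mathbb R$ by $\phi B$, where $\phi$ is a smooth step function on $\mathbb R$. ∎

### 3.2 Infinite mass

Let $\sigma$ be the standard odd involution of $\mathbb F^{1|1}$. Choose a smooth real function $m$ on $(0,\infty)$ with $m(x)=1/x$ for $x\le1$ and $m(x)=0$ for $x\ge2$. On constant paths, the following example is the one in [U]; see also [ST11, Remark 3.16]. We need it on all paths.

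**Proposition 3.2.** *There is a theory $M$ over $\mathbb R$, of degree and order $0$, which vanishes over $(-\infty,0]$ and over $(0,\infty)$ is transport for the superconnection $d+m\sigma$ on $\mathbb F^{1|1}$.*

*Proof.* Let $\mathcal S\subset\mathcal O(\mathbb R)$ be the ideal of functions vanishing on $(-\infty,0]$. Take $V=\mathcal S\hat\otimes\mathbb F^{1|1}$ and $W=\mathcal S\hat\otimes(\mathbb F^{1|1})^*$.

We first identify pullbacks of $\mathcal S$. Let $\mathfrak s$ be the Fréchet space of sequences that are $O(2^{-jN})$ for every $N$. Choose dyadic cutoffs with $\sum_{j\ge0}\chi_j^2=1$ on $(0,\infty)$, where $\chi_0$ is supported in $[1/2,\infty)$ and $\chi_j$ at scale $2^{-j}$ for $j\ge1$. The maps
$$g\mapsto(\chi_jg),\qquad (g_j)\mapsto\sum\chi_jg_j$$
exhibit $\mathcal S$ as a module retract of $\mathcal O(\mathbb R)\hat\otimes\mathfrak s$. Pull this retract back along $f\colon S\to\mathbb R$. The same formulas identify $f^*\mathcal S$ with the functions all of whose derivatives are $O(f_+^N)$ for every $N$, where $f_+=\max(f_{\rm red},0)$. Likewise $f^*\mathcal S\otimes g^*\mathcal S$ consists of the functions whose derivatives are $O(\min(f_+,g_+)^N)$ for every $N$.

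Given a superinterval, let $\delta$ be the minimum of the reduced path on $[a,b]$. Where $\delta\le0$, put $U=0$. Where $\delta>0$, solve $DU=m(\gamma)\sigma U$. If $m(\gamma)=\mu+\theta\nu$ and $U=U_0+\theta U_1$, this equation reads
$$U_1=\mu\sigma U_0,\qquad \partial_tU_0=(-\mu^2+\nu\sigma)U_0.$$
Since $\nu$ is odd, $U_0$ is $\exp(-\int\mu^2)$ times a finite Dyson series. Put $A=\int_{t_a}^{t_b}\gamma_{\rm red}^{-2}\,dt$. As $m(x)^2\ge x^{-2}-1$, each derivative of $U(b,a)$ is $O(\delta^{-N}e^{-A})$ for some $N$.

The speed of the reduced path is locally bounded, so
$$\delta^{-1}\le\gamma_{\rm red}(t)^{-1}+CA\qquad(t_a\le t\le t_b).\tag{6}$$
Thus $\delta^{-N}e^{-A}=O(\gamma_{\rm red}(t_a)^{-N})$ for every $N$. For $v\in V_a$, all derivatives of $Uv$ are consequently $O(\delta^N)$ for every $N$, with bounds continuous in $v$. So $Uv$ extends smoothly by zero and belongs to $V_b$. The same argument applies to $W$.

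If the reduced length $\ell$ is positive, averaging (6) over $t$ gives $\delta^{-1}\le(A/\ell)^{1/2}+CA$. Then all derivatives of $U$ itself are $O(\delta^N)$ for every $N$, so $U$ defines $R\in V_b\otimes W_a$.

Relations (1) hold where the whole path is positive. At all other parameters, both sides vanish to infinite order. ∎

Write $\Pi E=E\otimes\mathbb F^{0|1}$. The theory $E\otimes M$ gives a concordance
$$0\sim E\oplus\Pi E.\tag{7}$$
Hence **concordance classes form a group**. The operator $T$ of this concordance is $e^{-m^2}T_E\otimes1$, so the concordance is massive if $E$ is.

### 3.3 Massive theories

For a positive function $f$ on $\mathfrak X$, define $E^{(f)}$ by evaluating $E$ with the Euclidean structure $(f\circ\gamma)D$ in place of $D$. This preserves the order and changes $Q$ to $Q/f$. Taking $f$ to be a function on $\mathbb R$ shows that $E\sim E^{(1/2)}$, by a massive concordance if $E$ is massive.

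For a constant $\epsilon>0$, rescaling slows paths down by the automorphism $\delta_\epsilon(t,\theta)=(\epsilon^2t,\epsilon\theta)$:
$$U^{(\epsilon)}_\gamma(b,a)=U_{\gamma\circ\delta_\epsilon}(\delta_\epsilon^{-1}b,\delta_\epsilon^{-1}a).$$

**Theorem 3.3.** *A theory that is massive everywhere is concordant to $0$, by a concordance that is massive everywhere.*

*Proof.* Put $\epsilon_j=2^{-j}$. We show that $E^\infty=\bigoplus_{j\ge0}E^{(\epsilon_j)}$, suitably completed, is a theory.

*Step 1: state modules.* Precomposition with $\delta_\epsilon$ defines a smooth map $J\times[0,1]\to J$. Let $\tilde V$ be the pullback of $V$. Make $\mathfrak s$ a module over $\mathcal O([0,1])$ by evaluation at the points $\epsilon_j$, and put
$$V^\infty=\tilde V\otimes_{\mathcal O([0,1])}\mathfrak s.$$
Define $W^\infty$ similarly. These constructions commute with pullback in $J$.

Truncations of sequences converge to the identity. Hence elements of these modules, and of their tensor products, are determined by their components. In particular, $V_a^\infty$ consists of the sequences $v_j\in V_a^{(\epsilon_j)}$ that lift to rapidly decreasing sequences in $\tilde V_a$. The pairing $\sum w_jv_j$ converges and is continuous.

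Call a sequence of continuous linear maps $\Lambda_j$ *tempered* if for each seminorm $p$ there are a seminorm $q$ and an $N$ with $p(\Lambda_jv)\le\epsilon_j^{-N}q(v)$. Such a sequence acts continuously on rapidly decreasing sequences.

*Step 2: decay on slow paths.* Fix $\gamma$. Over $Y=S\times\mathbb R^{1|1}\times[0,1]$, with coordinates $(s,x,\epsilon)$, consider the paths
$$z\longmapsto\gamma_s(x\,\delta_\epsilon z).$$
This family is smooth up to $\epsilon=0$, where its paths are constant. Let $\tilde U(y;x,\epsilon)$ and $\tilde R(y;x,\epsilon)$ be the values of $E$ on it from $0$ to $y$. For $\epsilon>0$,
$$\tilde U(y;x,\epsilon)=U^{(\epsilon)}(x\,\delta_\epsilon y,x).$$
Apply (F2) over $Y$ to write
$$\tilde R(1;x,\epsilon)=\alpha(x+\epsilon^2)\beta(x),\qquad \kappa(x)=\beta(x)\alpha(x).$$
Here $\alpha(x)$ is a row in $\tilde V_x$ and $\beta(x)$ is a column in $\tilde W_x$. Their dependence on $s,\epsilon$ is suppressed.

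By (3), $\kappa$ has spectral radius less than $1$ at $\epsilon=0$. On a compact set, some fixed power $\kappa^q$ therefore has norm at most $1/4$ there. For small $\epsilon$, any $q$ consecutive factors of
$$\kappa_p(x)=\kappa(x+(p-1)\epsilon^2)\cdots\kappa(x+\epsilon^2)\kappa(x)$$
then have product of norm at most $1/2$. Thus $\|\kappa_p\|\le Ce^{-cp}$, with $c>0$, as long as the points stay in that compact set.

A derivative of order $N$ in $(s,x)$ produces at most $p^N$ terms. Each has at most $N$ differentiated factors and at most $N+1$ undifferentiated blocks. So
$$\|\partial^N\kappa_p\|\le C_Np^Ne^{-cp}.\tag{8}$$

Now fix $a\le b$, of reduced length $\ell$. Where $\ell>2\epsilon^2$, relations (1) give
$$R^{(\epsilon)}(b,a)=\alpha(b)G_\epsilon\beta(a),\qquad G_\epsilon=\beta(b')U^{(\epsilon)}(b',a')\alpha(a'),\tag{9}$$
with $a'=a+\epsilon^2$ and $b'=b-\epsilon^2$. Near a given parameter, write $b'=x\,\delta_\epsilon y$, where $x=a'+p\epsilon^2$ and the reduced time of $y$ lies in $(0,2)$. Then
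$$G_\epsilon=\big[\beta(x\,\delta_\epsilon y)\tilde U(y;x,\epsilon)\alpha(x)\big]\,\kappa_p(a').$$
The bracket is a smooth $\mathcal L(\ell^1)$-valued function of $(y,s,x,\epsilon)$, including at $\epsilon=0$. The derivatives of $y$ along $S$ are $O(\epsilon^{-2})$, and $p=\ell/\epsilon^2+O(1)$. By (8),
$$\|\partial^NG_\epsilon\|\le C_N\epsilon^{-2N}e^{-c\ell/\epsilon^2}.\tag{10}$$
The finitely many $\epsilon_j$ that are not small will not affect convergence.

*Step 3: the operators.* Let $y_j=\delta_{\epsilon_j}^{-1}(a^{-1}b)$. Choose a smooth function $\psi$ of time, equal to $1$ for $t\le3$ and $0$ for $t\ge4$. We split $U^{(\epsilon_j)}(b,a)$ using $\psi(y_j)$ and $1-\psi(y_j)$.

By (9), the second part lifts to the map
$$\alpha(b)\,(1-\psi(y_j))G_{\epsilon_j}\,\beta(a)\colon\tilde V_a\to\tilde V_b.$$
This sequence is tempered by (10).

For the first part, let $\tilde V_Y$ be the pullback of $\tilde V$ to $Y$. Restriction to $x=a$ is a quotient map onto $\tilde V_a$, and remains one after tensoring with $\mathfrak s$. For $v\in\tilde V_Y$, put
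$$h_v(y)=\tilde U(y;x,\epsilon)v(x),\qquad x=b\,\delta_\epsilon(y)^{-1}.$$
The map $v\mapsto h_v$ is continuous into $\mathcal O(\mathbb R^{1|1}_{\ge0})\hat\otimes\tilde V_b$. By the chain rule, the substitutions $g\mapsto(\psi g)(y_j)$ are tempered maps $\mathcal O(\mathbb R^{1|1}_{\ge0})\to\mathcal O(S)$. Hence $v\mapsto\psi(y_j)h_v(y_j)$ is tempered. Its restriction to $\epsilon=\epsilon_j$ is $\psi(y_j)U^{(\epsilon_j)}(b,a)v(a)$.

Thus $\bigoplus U^{(\epsilon_j)}$ is a continuous map $V_a^\infty\to V_b^\infty$. Exchanging the two ends proves the same for $W^\infty$.

If $a<b$, then $\ell$ is bounded below on compact sets. By (10), $G_{\epsilon_j}$ decreases faster than every power of $\epsilon_j$. The basis vectors of $\mathfrak s$ grow only polynomially in $\epsilon_j^{-1}$, so (9) shows that $\sum R^{(\epsilon_j)}$ converges in $V_b^\infty\otimes W_a^\infty$.

Relations (1) hold componentwise. The construction respects the symmetries, since transport for a connection on $L$ is unchanged by rescaling. So $E^\infty$ is a theory. It is massive, since its supercharge is $\bigoplus2^jQ$.

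*Step 4: the swindle.* By construction, $E^\infty\cong E\oplus(E^\infty)^{(1/2)}$. Hence (7) gives
$$E\ \sim\ E\oplus E^\infty\oplus\Pi E^\infty\ \sim\ E\oplus(E^\infty)^{(1/2)}\oplus\Pi E^\infty\ \cong\ E^\infty\oplus\Pi E^\infty\ \sim\ 0.$$
All these concordances are massive. ∎

## 4. K-theory cycles

A *cycle* $(\mathcal H,F)$ on $\mathfrak X$ consists of a countably generated continuous field of graded Hilbert spaces and an odd self-adjoint operator with $F^2-1$ compact. The field carries a $\tau$-twisted unitary action and a $Cl_n$-action with unitary generators. *Compact* means locally a uniform limit of finite sums $\xi\langle\eta,\cdot\rangle$, with $\xi,\eta$ continuous sections. A homotopy is a cycle on $\mathfrak X\times[0,1]$.

The group of homotopy classes is $K^{\tau+n}(\mathfrak X)$. This is Kasparov's model of representable K-theory; see [EM, TXL, FHT] for it and the Fredholm model.

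The norm of a compact operator is continuous on the base. Thus the set where $F$ is invertible is open, and there $F-\operatorname{sgn}F$ is compact. A cycle is *degenerate* if $F^2=1$.

**(K1) Shrinking.** Suppose a subfield $\mathcal E\subset\mathcal H$ is preserved by $F$, and $F^2-1$ can be approximated using sections $\xi,\eta$ of $\mathcal E$. Then $(\mathcal H,F)$ is homotopic to $(\mathcal E,F)$, through the field that is $\mathcal H$ over $[0,1)$ and $\mathcal E$ over $1$. In particular, degenerate summands can be removed.

**(K2) Excision.** Suppose two cycles are invertible off a closed set $C$, and over an open set $O\supset C$ they are homotopic through cycles invertible off $C$. Then they have the same class. Indeed, choose $\phi$ supported in $O$ and equal to $1$ near $C$. Replace $F$ by $\phi F+(1-\phi)\operatorname{sgn}F$, and use (K1) to replace each field by the extension by zero of its restriction to $O$.

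A *standard cycle* is $(\mathcal N,\sigma)$, where
$$\mathcal N=\bigoplus_{i,l}Z_{il}\otimes\mathbb F^{1|1}.$$
Here $(O_i)$ is a locally finite family of open sets, precompact in the orbit space, and the $Z_{il}$ are countably many smooth bundles over $O_i$, extended by zero.

**Lemma 4.1.** *Suppose $(\mathcal H,F)$ has class zero.*

*(a) For some standard cycle and some odd self-adjoint compact $B$, the operator $(F\oplus\sigma)+B$ on $\mathcal H\oplus\mathcal N$ is invertible.*

*(b) After adding a degenerate cycle, $(\mathcal H,F)$ is isomorphic to a compact perturbation $(\mathcal N,\sigma+B)$ of a standard cycle.*

*Proof.* First we show that every degenerate cycle $(\mathcal D,H)$ is a summand of a standard one. Let $\iota v=v\otimes e_0$, where $e_0\in\mathbb F^{1|1}$ is the even basis vector. Then $(\iota+\sigma\iota H)/\sqrt2$ embeds $(\mathcal D,H)$ as a summand of $(\mathcal D\otimes\mathbb F^{1|1},\sigma)$.

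On a small chart $O_i$, the twisted action, the grading and the Clifford generators combine into an action of a compact group $\Gamma$. Kasparov's stabilization theorem [K] gives an adjointable isometry $u$ of $\mathcal D|_{O_i}$ into the trivial field $\ell^2$. The map $v\mapsto(g\mapsto u(g^{-1}v))$ is an equivariant adjointable isometry into $L^2(\Gamma;\ell^2)$. By Peter–Weyl, it gives an isometry $u_i$ into a countable sum of smooth bundles $Z_{il}$. Patch these by $v\mapsto(\phi_iu_iv)_i$, where $\sum\phi_i^2=1$. This proves the claim.

Next we use a familiar telescoping argument. Call a cycle *trivial* if a compact perturbation of it is invertible, equivalently degenerate. For any cycle $z$ with operator $F$, the sum $z\oplus\Pi z$ is trivial, because
$$\big(F\otimes1+(1-F^2)\otimes\sigma\big)^2=F^2+(1-F^2)^2\ge3/4.$$
Let $z_t$ be a homotopy from $(\mathcal H,F)$ to zero. The cycle $z_s\oplus\Pi z_t$ over $\mathfrak X\times[0,1]^2$ has this invertible perturbation along $s=t$. Extend the compact perturbation off the diagonal and average it. The result is invertible for $|s-t|\le\delta(x)$, for some continuous $\delta>0$.

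Let $z^j$ be the pullback of $z_t$ along $t=\min(1,j\delta(x))$. Locally, $z^j=0$ for large $j$. Every bracket in
$$z^0\oplus(\Pi z^1\oplus z^1)\oplus(\Pi z^2\oplus z^2)\oplus\cdots=(z^0\oplus\Pi z^1)\oplus(z^1\oplus\Pi z^2)\oplus\cdots$$
is trivial. So there is a degenerate cycle $d$ such that $z^0\oplus d$ is a compact perturbation of a degenerate cycle $d'$. Embedding $d$ in a standard cycle gives (a). Embedding $d'$ gives (b). ∎

**Elementary operators.** Suppose a field is generated by given smooth subbundles over open sets. An *elementary* operator is a locally finite sum of terms of the following kind: orthogonal projection onto one subbundle, followed by a smooth bundle map to another, compactly supported in their common domain.

Every compact operator can be approximated by elementary ones, within any positive continuous tolerance. To see this, approximate the sections $\xi,\eta$, use a partition of unity, and average. Oddness and self-adjointness can be preserved.

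**Standard theories.** Let $B$ be elementary on $\mathcal N$, or on a sum $\mathcal E\oplus\mathcal N$. For each $i$ it involves only finitely many $Z_{il}$, and only over a compact subset of $O_i$. Let $Z_i$ be their sum. Choose a smooth $f_i\colon\mathfrak X\to[0,1]$, supported in $O_i$ and equal to $1$ near that compact set. Put
$$N=\bigoplus_iE_{Z_i}\otimes f_i^*M.\tag{11}$$
Each summand extends by zero by Lemma 2.2, and the sum is locally finite.

The state space $N_x\subset\mathcal N_x$ is the sum of the $Z_{i,x}\otimes\mathbb F^{1|1}$ with $f_i(x)>0$. On these the supercharge is $Q_N=\sigma/f_i$. Thus $N$ is massive, and $Q_N=\sigma$ on every summand that $B_x$ involves.

## 5. The index

We use spectral cutoffs, as in [BE2]. Here their existence follows from the axioms.

Write $T=\alpha\beta$ and $\kappa=\beta\alpha$. For $0<r<1$, let $X_r$ be the open set where $\kappa$ has no eigenvalue of modulus $r$. These sets are invariant and cover $X$. Over $X_r$, for $|z|=r$,
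$$(z-T)^{-1}=z^{-1}\big(1+\alpha(z-\kappa)^{-1}\beta\big).$$
Let $p_r$ be the Riesz projection of $\kappa$ for $|z|>r$. Then
$$P_r:=1-\frac1{2\pi i}\oint_{|z|=r}(z-T)^{-1}dz=\alpha\,\kappa^{-1}p_r\,\beta.$$
So $P_r$ is an invariant smoothing idempotent that commutes with $Q$. Its image is a smooth finite-rank bundle, isomorphic through $\beta$ to the image of $p_r$.

The projections $P_r$ commute and increase as $r$ decreases. By (2), all eigenvalues of $Q_x$ on $\ker P_r$ lie in $\Omega$. On each bundle $(P_{r'}-P_r)V$, with $r'<r$, holomorphic functional calculus therefore defines a smooth odd involution $\operatorname{sgn}Q$, using the function $\mu\mapsto\operatorname{sign}\operatorname{Re}\mu$.

Choose *cutoff data*: a locally finite smooth partition of unity $(\rho_i)$ with $\operatorname{supp}\rho_i\subset X_{r_i}$. Write $P_i=P_{r_i}$, and put
$$\mathcal E_x=\sum_{\rho_i(x)>0}P_iV_x,\qquad F=\sum_i\rho_i\operatorname{sgn}(Q)(1-P_i).\tag{12}$$
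Choose a metric on $\mathcal E$, smooth on each $P_iV|_{\{\rho_i>0\}}$, for which $P_i$ and $\operatorname{sgn}(Q)(1-P_i)$ are self-adjoint wherever $\rho_i>0$.

Such metrics exist. Near $x$, consider the finitely many $P_i$ with $x\in\operatorname{supp}\rho_i$. Make their successive differences orthogonal, and average over $\operatorname{sgn}Q$ and the symmetries. The conditions are convex, so these local metrics can be patched.

The bundles $P_iV|_{\{\rho_i>0\}}$ generate a continuous field $\mathcal E$. On it $\chi=\sum\rho_iP_i$ is compact and $F^2=(1-\chi)^2$. So $(\mathcal E,F)$ is a cycle, and we define
$$\operatorname{ind}E=[\mathcal E,F].$$

The allowed metrics form a convex set. Two choices of cutoff data are joined over $\mathfrak X\times[0,1]$ by the partition of unity $\{(1-s)\rho_i\}\cup\{s\rho_j'\}$. Hence the class is independent of all choices.

The index commutes with pullback, so it is a concordance invariant. It is additive, as one sees by choosing common cutoff data. For $E_Z$ we have $Q=0$ and $P_r=1$, so $\operatorname{ind}E_Z=[Z]$.

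## 6. Injectivity

Suppose $\operatorname{ind}E=0$, and let $(\mathcal E,F)$ be the cycle (12). By Lemma 4.1(a) and approximation, there is an odd self-adjoint elementary $B$ such that $(F\oplus\sigma)+B$ is invertible on $\mathcal E\oplus\mathcal N$. Let $N$ be the theory (11).

The orthogonal projection of $\mathcal E$ onto $P_iV$ is $P_i$, which is smoothing. So $B$ defines a smoothing operator for $E\oplus N$. At $x$ it vanishes on the spectral complement $\bigcap_{\rho_i(x)>0}\ker P_i$ of $\mathcal E_x$.

Next we replace $Q$ by $F$ on $\mathcal E$. Choose further cutoff data $(\rho'_j,r'_j)$ with $r'_j<r_i$ whenever the supports of $\rho'_j$ and $\rho_i$ meet. Put $P'_j=P_{r'_j}$ and $\chi'=\sum\rho'_jP'_j$. The operator
$$B'=(F-Q)\chi'=\sum_{i,j}\rho_i\rho'_j\operatorname{sgn}(Q)(P'_j-P_i)-Q\chi'$$
is odd and smoothing.

We claim that $(E\oplus N)+(B'+B)$ is massive. At $x$, its supercharge is block diagonal, with blocks of four kinds.

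1. One block is the sum of $\mathcal E_x$ and the summands of $N_x$ with $f_i(x)=1$. Since $\chi'=1$ on $\mathcal E_x$, the supercharge here is $(F\oplus\sigma)+B$. It is self-adjoint and invertible.
2. On each other summand of $N_x$ it is $\sigma/f_i(x)$.
3. The $P'_j$ with $\rho'_j(x)>0$ cut finitely many finite-dimensional pieces out of the spectral complement of $\mathcal E_x$. On each, the supercharge is $(1-c)Q+c\operatorname{sgn}Q$ for some $c\in[0,1]$.
4. On the common kernel of these $P'_j$ it is $Q$.

In the first two cases the eigenvalues are real and nonzero. In the last two they lie in $\Omega$, because those of $Q$ do and each sector of $\Omega$ is convex. This proves the claim.

Theorem 3.3 and Proposition 3.1 now give
$$E\ \sim\ E\oplus N\ \sim\ (E\oplus N)+(B'+B)\ \sim\ 0.$$
Concordance classes form a group, so the index is injective.

## 7. Surjectivity

Call a K-theory class *realized* if it is the index of a theory. Finite-rank bundles do not suffice in general, for example when $\tau$ is not torsion.

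**Lemma 7.1.** *If $\mathfrak X=O'\cup O''$ is an open cover and $\xi$ vanishes on both sets, then $\xi$ is realized.*

*Proof.* Pull a null-homotopy over $O''$ back along a function that is $0$ near $\mathfrak X\setminus O''$ and $1$ near $\mathfrak X\setminus O'$. This represents $\xi$ by a cycle $z$ that is zero off a closed set $C_0\subset O'$. Choose closed subsets of $\mathfrak X$
$$C_0\subset C_1\subset C_2\subset C_3\subset O',$$
each contained in the interior of the next.

By Lemma 4.1(b), $z|_{O'}$ plus a degenerate cycle has the form $(\mathcal N,\sigma+B)$. It is invertible off $C_0$. Replace $B$ by an elementary approximation so close that the straight-line homotopy is invertible off $C_1$. With $N$ as in (11), the theory $N+B$ over $O'$ is massive off $C_1$.

Theorem 3.3 gives a massive concordance from $N+B$ to zero over $O'\setminus C_1$. Pull it back along the graph of a function that is negative near $C_2$ and greater than $1$ outside the interior of $C_3$. By Lemma 2.2 we obtain a theory $E$ over $\mathfrak X$. It equals $N+B$ on an open set $O\supset C_2$, vanishes off $C_3$, and is massive off $C_1$.

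It remains to compute $\operatorname{ind}E$. Near a massive point, $P_r=0$ for a suitable $r$ close to $1$. We can therefore choose cutoff data with $\mathcal E=0$ off $C_2$. Over $O$ the supercharge $Q_N+B$ is self-adjoint, so there we may use the metric induced from $\mathcal N$.

Over $O$, define $F'$ on $\mathcal N_x$ by formula (12) on $N_x$ and by $\sigma$ on its orthogonal complement. Then $F'-\sigma$ is compact. Indeed, near any point the summands involved in $B$ form a vector bundle, on which $F'$ is smooth. On each other summand of $N$ we have $T=e^{-1/f_i^2}$, so the cutoff projections vanish near $\{f_i=0\}$.

By (K1), $(\mathcal E,F)|_O$ is homotopic to $(\mathcal N,F')$. The straight line joins $F'$ to $\sigma+B$. Both homotopies are invertible off $C_2$, where $F'=\operatorname{sgn}(\sigma+B)$. Excision (K2) gives $\operatorname{ind}E=[z]=\xi$. ∎

**Lemma 7.2.** *If $\xi$ is realized on open sets $O'$ and $O''$, then it is realized on their union.*

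*Proof.* Let $E'$ and $E''$ realize the restrictions. By §6 they are concordant over $O'\cap O''$. Glue this concordance to the pullbacks of $E'$ and $E''$. This gives a theory over
$$\big(O'\times(-\infty,0)\big)\ \cup\ \big((O'\cap O'')\times\mathbb R\big)\ \cup\ \big(O''\times(1,\infty)\big).$$
This open set has nonempty convex fibres over $O'\cup O''$, so it has a smooth section. Let $E$ be the pullback along it.

The section is homotopic to the constant $-1$ over $O'$, and to the constant $2$ over $O''$. So $\xi-\operatorname{ind}E$ vanishes on both sets. It is realized by Lemma 7.1, and adding $E$ realizes $\xi$. ∎

Every class is realized near each orbit. Given a cycle $(\mathcal H,F)$ and a point $x$, choose $c\in(0,1)$ outside the spectrum of $F_x^2$. Near the orbit of $x$, the spectral projection of $F^2$ below $c$ is compact, so its image is a bundle $Z$. On its complement $F$ is invertible. Give $Z$ a smooth structure and a connection. Then the class is locally $\operatorname{ind}E_Z$.

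The orbit space is metrizable and has finite covering dimension $d$. Hence every open cover has a refinement consisting of $d+1$ families of pairwise disjoint open sets. A given class is therefore realized on each of $d+1$ open sets covering $\mathfrak X$. Applying Lemma 7.2 $d$ times realizes it on $\mathfrak X$. This completes the proof of Theorem A. ∎

## 8. Dimensional reduction of arbitrary theories

The main theorem of [St1] computes the dimensional reduction of the theories $E_Z$. Theorem A extends it to every theory of finite order.

**Corollary B.** *Let a finite group $G$ act on a compact manifold $X$, and let $E$ be a complex untwisted theory of degree $0$ and finite order over $X/\!\!/G$. The dimensional reduction of its partition function, in the sense of [St1], represents $\operatorname{ch}_G\big((\operatorname{ind}E)^*\big)$. In particular, its class lies in the lattice $\operatorname{ch}_G(K^0_G(X))$.*

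The dual appears because [St1] traverses circles in the opposite direction.

*Proof.* Since $X$ is compact, $\operatorname{ind}E=[Z]$ for a graded equivariant bundle $Z$. By Theorem A, $E\sim E_Z$. Dimensional reduction is natural, and concordant closed forms are cohomologous. The result follows from [St1, Theorem 1] applied to $Z^*$. ∎

## References

[BE1] D. Berwick-Evans, *Twisted equivariant differential K-theory from gauged supersymmetric mechanics*, arXiv:1510.07893.

[BE2] D. Berwick-Evans, *The families analytic index for 1|1-dimensional Euclidean field theories*, arXiv:2303.09207.

[C] P. Cheung, *Supersymmetric field theories and cohomology*, arXiv:0811.2267.

[D] F. Dumitrescu, *Superconnections and parallel transport*, Pacific J. Math. 236 (2008), 307–332.

[EM] H. Emerson and R. Meyer, *Equivariant representable K-theory*, J. Topol. 2 (2009); arXiv:0710.1410.

[FHT] D. Freed, M. Hopkins and C. Teleman, *Loop groups and twisted K-theory I*, J. Topol. 4 (2011); arXiv:0711.1906.

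[GP] D. Grady and D. Pavlov, *Extended field theories are local and have classifying spaces*, arXiv:2011.01208.

[HST] H. Hohnhold, S. Stolz and P. Teichner, *From minimal geodesics to supersymmetric field theories*, CRM Proc. Lecture Notes 50 (2010).

[K] G. Kasparov, *Hilbert C\*-modules: theorems of Stinespring and Voiculescu*, J. Operator Theory 4 (1980), 133–150.

[NS] J. A. Navarro González and J. B. Sancho de Salas, *$C^\infty$-Differentiable Spaces*, Lecture Notes in Math. 1824, Springer, 2003.

[St1] A. Stoffel, *Dimensional reduction and the equivariant Chern character*, arXiv:1703.00314.

[St2] A. Stoffel, *Supersymmetric field theories from twisted vector bundles*, arXiv:1801.03016.

[ST04] S. Stolz and P. Teichner, *What is an elliptic object?*, London Math. Soc. Lecture Note Ser. 308 (2004).

[ST11] S. Stolz and P. Teichner, *Supersymmetric field theories and generalized cohomology*, Proc. Sympos. Pure Math. 83 (2011); arXiv:1108.0189.

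[T] F. Trèves, *Topological Vector Spaces, Distributions and Kernels*, Academic Press, 1967.

[TXL] J.-L. Tu, P. Xu and C. Laurent-Gengoux, *Twisted K-theory of differentiable stacks*, Ann. Sci. École Norm. Sup. 37 (2004); arXiv:math/0306138.

[U] P. Ulrickson, *Supersymmetric Euclidean field theories and K-theory*, arXiv:1901.02110.
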